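\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage{hyperref}

\title{Lim Cohen--Macaulay sequences in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ge{\geqslant}
\def\le{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ux}{\underline{x}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
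\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{cl}{Claim}
\newtheorem*{clproof}{Proof of Claim}
\numberwithin{equation}{thm}

\begin{document}
\tolerance=9999

\begin{abstract}
We prove that every three-dimensional complete Noetherian local domain of mixed characteristic with perfect residue field has a lim Cohen--Macaulay sequence of modules. This establishes the conjecture of Bhatt--Hochster--Ma in the first nontrivial dimension in mixed characteristic. The ring need not admit a perfectoid tower, and no condition is imposed on the singularities of its generic fiber.
\end{abstract}

\maketitle
\markboth{}{}

\tableofcontents

\section{Introduction}
Lim Cohen--Macaulay sequences were defined by Bhatt--Hochster--Ma \cite{BHM} as an asymptotic substitute for small Cohen--Macaulay modules. They are sequences of finitely generated modules on which the higher Koszul homology of a system of parameters is negligible compared with the number of generators. Bhatt--Hochster--Ma conjectured that every complete local domain with algebraically closed residue field has such a sequence; see \cite[Conjecture 1.1]{IS} and \cite{HS26}. In dimension at most two one can use the normalization, and in characteristic $p$ one can use Frobenius pushforwards \cite{BHM}.

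In characteristic zero, counterexamples to the small Cohen--Macaulay conjecture were recently given in \cite{Anghel26,Chen26,OA26a}. Anghel--Chindea \cite{AC26} then showed that even lim Cohen--Macaulay sequences need not exist in dimension three.

In mixed characteristic, Bhatt--Hochster--Ma constructed sequences for certain special rings. Ishiro--Shimomoto \cite{IS} obtained them from $\delta$-structures and from the perfectoid towers of Ishiro--Nakazato--Shimomoto \cite{INS25}, and for this reason asked which rings admit perfectoid towers. Yamaguchi \cite{Yamaguchi26} showed that towers arising from $(R,(p))$ often do not exist, for instance over the three-dimensional ring $W(k)\llbracket x,y,z\rrbracket/(p^2+x^p+yz)$. Serre's positivity conjecture, the original motivation for these sequences, has since been proved without constructing them; see \cite{OA26b,Ma26}.

We show that the sequences always exist in dimension three.

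\begin{thm}[Theorem \ref{thm main}] \label{main thm 1}
Let $R$ be a three-dimensional complete Noetherian local domain of mixed characteristic with perfect residue field. Then $R$ has a lim Cohen--Macaulay sequence.
\end{thm}

Consequently, every complete local ring of dimension at most three with perfect residue field of positive characteristic has such a sequence (Corollary \ref{cor dim at most three}). In view of \cite{AC26}, the conjecture in dimension three holds in positive and in mixed characteristic, and fails only in equal characteristic zero.

Theorem \ref{main thm 1} combines two statements. A \emph{toric presentation} of $R$ is, roughly, an alteration of $\Spec R[1/p]$ which is finite \'etale over a complete intersection in a smooth toric variety; see Definition \ref{defn presentation}.

\begin{thm}[Theorems \ref{thm presentation} and \ref{thm criterion}]
Let $R$ be a complete Noetherian local domain of mixed characteristic with perfect residue field.
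\begin{enumerate}
\item If $\dim R=3$, then $R$ has a toric presentation.
\item In any dimension, if $R$ has a toric presentation, then it has a lim Cohen--Macaulay sequence.
\end{enumerate}
\end{thm}

The proof of (1) splits the branch locus of a projection into sections, as in de Jong's work on alterations \cite{dJ96}. For (2), we tilt a tubular neighborhood of the complete intersection. This idea, and the approximation lemma that it requires, come from Scholze's work on the weight-monodromy conjecture \cite{Scholze12}; we use the Witt vector form of that lemma due to Kedlaya--Liu \cite{KL15}. The passage to finite level is in the spirit of Andreatta \cite{Andreatta06}. The main difficulty is to return from the neighborhood to $R$: simply imposing the equations produces twists by line bundles whose cohomology is not negligible. We instead take high roots of the equations in a matrix ring, using the linear matrix factorizations of Backelin--Herzog \cite{BH89}. This makes the twists arbitrarily small.

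Our sequences consist of modules and are not perfectoid towers. We do not prove the existence of small Cohen--Macaulay modules, and we do not expect Theorem \ref{main thm 1} to hold in higher dimension (Remark \ref{rem higher dim}).

Section 2 collects the tools. Section 3 constructs toric presentations. Section 4 studies the tubular neighborhood and its tilt, and Section 5 proves the main results. An estimate for Koszul homology is proved in Appendix A.

\section{Preliminaries}
\begin{notation}
Let $k$ be a perfect field of characteristic $p>0$. The letters $q,q_0,q_1$ denote powers of $p$.
\begin{enumerate}
\item $A:=W(k)\llbracket x_1,\dots,x_{d-1}\rrbracket$ with $d\ge2$, and $R\supseteq A$ is a local ring which is finite over $A$. We put $\ux:=x_1,\dots,x_{d-1}$.
\item Complexes are indexed homologically. For a section $a$ of a line bundle $L$, we write $K(a;M):=[M\otimes L^{-1}\xrightarrow{a}M]$, and similarly for several sections.
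\item For a bounded complex $G$ with finitely generated homology over $A$, we put
\[
\beta_i(G):=\ell_A\bigl(H_i(K(p,\ux;G))\bigr),\quad
\beta'(G):=\sum_{i\ne0}\beta_i(G),\quad
\chi(G):=\sum_i(-1)^i\beta_i(G).
\]
Thus the $\beta_i(G)$ are the ranks of the terms of the minimal $A$-free resolution of $G$.
\item Toric varieties are smooth and defined over $\Z$, but need not be complete. A \emph{toric line bundle} is the line bundle of a torus-invariant divisor. We write $[m]\colon T\to T$ for the finite flat map extending the $m$-th power map of the torus.
\end{enumerate}
\end{notation}

\subsection{Lim Cohen--Macaulay sequences}
\begin{defn}[{\cite[Definition 1.1]{BHM}}]
A sequence $\{M_n\}$ of finitely generated $R$-modules of dimension $\dim R$ is \emph{lim Cohen--Macaulay} if, for some (equivalently, every) system of parameters $\underline y$ and every $i\ge1$, the length of $H_i(\underline y;M_n)$ is $o(\nu(M_n))$. Here $\nu$ denotes the least number of generators.
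\end{defn}

It is enough to construct complexes. The argument resembles the construction of Cohen--Macaulay approximations in \cite{AB89}.

\begin{lem} \label{lem complexes}
Fix $b\ge0$. Suppose that for every $\delta>0$ there is $G\in D^b(R)$ with finitely generated homology such that $\beta_i(G)=0$ for $|i|>b$, $\chi(G)>0$ and $\beta'(G)\le\delta\chi(G)$. Then $R$ has a lim Cohen--Macaulay sequence.
\end{lem}
\begin{proof}
Let $\beta:=\sum_i\beta_i(R)$. We modify $G$ until it is a module.

Suppose that the highest nonzero homology of $G$ lies in degree $j\ge1$. Let $F$ be the minimal $A$-free resolution of $G$. The quotient complex $F_{\ge j}$ is quasi-isomorphic to $N[j]$ for an $A$-module $N$, and $G\to N[j]$ is injective on $H_j$. By adjunction, this map factors through an $R$-linear map
\[
G\to G':=R\mathrm{Hom}_A(R,N)[j],
\]
which is also injective on $H_j$. The complex $G'$ has no homology in degrees $>j$, and $\sum_i\beta_i(G')\le\beta\beta'(G)$. Replace $G$ by the fiber of $G\to G'$, which has no homology in degrees $\ge j$. After at most $b$ steps, $G$ has no homology in positive degrees, and its homology lies in a range depending only on $b$ and $d$.

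Now suppose that the lowest nonzero homology lies in degree $j\le-1$. It is generated by $\beta_j(G)$ elements, so there is a map $R^{\beta_j(G)}[j]\to G$ which is surjective on $H_j$. Its cone has homology only in degrees $j+1,\dots,0$. We replace $G$ by this cone and repeat.

Each step changes the numbers $\beta_i$ by a bounded multiple of the current value of $\beta'$, and the number of steps is bounded. We therefore obtain a module $M$ with
\[
\beta'(M)+|\chi(M)-\chi(G)|\le c\,\delta\chi(G),
\]
where $G$ is the original complex and $c$ depends only on $R$ and $b$. For small $\delta$ we have $\chi(M)>0$, so $\dim M=d$. Since $\chi(M)\le\beta_0(M)\le\beta_0(R)\nu(M)$, letting $\delta\to0$ gives the result.
\end{proof}

The next lemma is proved in Appendix \ref{appendix}.

\begin{lem} \label{lem Koszul}
Let $Z$ be a proper scheme over $k\llbracket\ux\rrbracket$ with $\dim Z\le d-1$. Let $\cG$ be a coherent sheaf and $\cL_1,\dots,\cL_t$ line bundles on $Z$. For $\bn\in\Z^t$, put $\cL^{\bn}:=\bigotimes\cL_j^{n_j}$, $|\bn|:=\sum|n_j|$ and
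\[
h_i(q,\bn):=\ell\bigl(H_i(K(\ux^q;R\Gamma(Z,\cG\otimes\cL^{\bn})))\bigr).
\]
There is a constant $c$ such that, whenever $|\bn|\le q$,
\[
\sum_ih_i\le cq^{d-1},\qquad
\sum_{i\ne0}h_i\le c(1+|\bn|)q^{d-2},\qquad
\sum_i(-1)^ih_i=\rho q^{d-1}.
\]
Here $\rho$ is the rank of $H^0(Z,\cG)$ over $k\llbracket\ux\rrbracket$. It is positive if the support of $\cG$ dominates $\Spec k\llbracket\ux\rrbracket$.
\end{lem}

\subsection{Matrix factorizations}
\begin{lem}[cf.\ \cite{BH89}] \label{lem MF}
Let $v$ and $v_{jl}$ be finitely many sections of a line bundle, and let
\[
z=v^{q_0}+\sum_j\prod_{l=1}^{q_0}v_{jl}.
\]
Then there is a square matrix $\psi=vU+\psi'$ with $\psi^{q_0}=z\cdot\mathrm{id}$, where $U$ is an invertible integer matrix and the entries of $\psi'$ are $\Z$-linear combinations of the $v_{jl}$.
\end{lem}
\begin{proof}
Let $\zeta$ be a primitive $q_0$-th root of unity. Since $\Z[\zeta]$ is a ring of integer matrices, we may use coefficients in $\Z[\zeta]$. Start with the $1\times1$ matrix $v$ and add one product at a time. Suppose that $\psi_1^{q_0}=z_1$. Let $\psi_2$ be the cyclic permutation matrix with nonzero entries $v_{j1},\dots,v_{jq_0}$, and let $\Gamma:=\mathrm{diag}(1,\zeta,\dots,\zeta^{q_0-1})$. The matrices $\psi_1\otimes\Gamma$ and $1\otimes\psi_2$ commute up to $\zeta^{\pm1}$. The Gaussian binomial coefficients $\binom{q_0}{i}_\zeta$ vanish for $0<i<q_0$, so
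\[
(\psi_1\otimes\Gamma+1\otimes\psi_2)^{q_0}=z_1+\prod_lv_{jl}. \qedhere
\]
\end{proof}

\subsection{Tilting} \label{subsection tilting}
Our perfectoid rings are algebras over the completion of $W(k)[p^{1/p^\infty}]$. We write $\tau:=p^\flat$. A Huber pair is \emph{standard \'etale} over another one if it is obtained by a rational localization followed by a finite \'etale extension. We use the following facts.
\begin{enumerate}[label=(T\arabic*)]
\item A pair $(B,B^+)$ which is standard \'etale over a perfectoid pair is perfectoid, and $B^+/p=B^{\flat+}/\tau$. Tilting identifies rational subsets and finite \'etale covers \cite[Theorems 6.3 and 7.9]{Scholze12}.
\item In characteristic $p$, passing from a uniform pair to its completed perfection does not change the rational subsets or their finite \'etale covers \cite[Section 3.1]{KL15}.
\end{enumerate}

\section{Toric presentations of three-dimensional rings}
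In this section, we place a modification of a cover of the Noether normalization inside a toric variety as a complete intersection, in such a way that the branch locus of $R$ lies in the toric boundary.

\begin{defn} \label{defn presentation}
A \emph{toric presentation} of $R$ over $A$ consists of the following data.
\begin{enumerate}
\item A toric variety $T$ and a ring $A'=A\llbracket t_1,\dots,t_r\rrbracket$. We put $X:=T\times\Spec A'$.
\item Sections $f_1,\dots,f_s$ on $X$ of toric line bundles $L_1,\dots,L_s$, and an open and closed subscheme $Z$ of their zero scheme in $X[1/p]$ along which they form a regular sequence. The closure of $Z$ in $X$ is proper over $A$, and every irreducible component of $Z$ is dominant and generically finite over $\Spec A$.
\item A nonempty finite \'etale $Z$-scheme $Y$ with an $A$-morphism $Y\to\Spec R$.
\end{enumerate}
\end{defn}

\begin{thm} \label{thm presentation}
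If $R$ is a domain and $d=3$, then $R$ has a toric presentation over $A$, after a change of the variables of $A$.
\end{thm}

\subsection{The initial model}
\begin{setting}
Write $A=W(k)\llbracket x,y\rrbracket$. Choose a nonunit $g\in A\setminus pA$ such that $R[1/pg]$ is \'etale over $A$. After a change of variables, we may assume by Weierstrass preparation that $g$ is a distinguished polynomial in $y$. Let $D$ be the normalization of $W(k)\llbracket x\rrbracket$ in a splitting field of $g$, and let $h_1,\dots,h_m\in\mathfrak m_D$ be the distinct roots. Put
\[
U:=\Spec D[1/p],\qquad S:=\Spec D\llbracket y\rrbracket[1/p].
\]
Then $U$ is a Dedekind scheme and $S$ is a regular surface, flat over $U$ with regular fibers $S_b$. The equations $y=h_i$ define sections $\Gamma_i$ of $S\to U$. The pullback of $\Spec R$ to $S$ is \'etale outside $\bigcup\Gamma_i$. Let $\Sigma\subseteq U$ be the finite set of zeros of the differences $h_i-h_j$.

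Choose $t_1,\dots,t_r\in\mathfrak m_D$ generating $D[1/p]$ over $W(k)\llbracket x\rrbracket[1/p]$. Put $A'':=W(k)\llbracket x,t_1,\dots,t_r\rrbracket$ and $A':=A''\llbracket y\rrbracket$. Then $U$ is closed in $\Spec A''[1/p]$, and $S$ is its preimage in $\Spec A'[1/p]$.
\end{setting}

By a \emph{model} we mean data $(T,f,Z)$ as in Definition \ref{defn presentation} (1) and (2), together with a set of \emph{marked} invariant prime divisors of $T$, subject to two conditions. First, the projection to $\Spec A'$ exhibits $Z$ as an iterated blow-up of $S$ at closed points. Second, each marked divisor restricts to a regular, possibly empty, divisor on $Z$, and the sum of these is a reduced divisor with simple normal crossings. We call this sum the \emph{boundary}.

\begin{lem} \label{lem initial model}
There is a model with toric variety $T_0$ and $Z=S$, whose marked divisors $\Delta_b$ $(b\in\Sigma)$ satisfy $\Delta_b|_S=S_b$. Moreover, every section over $S$ of a toric line bundle extends to $T_0\times\Spec A'[1/p]$.
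\end{lem}
\begin{proof}
Let $\cN_0$ be the conormal bundle of $U$ in $\Spec A''[1/p]$. Let $\cM_\lambda$ run through the line bundles $\cO_U(b)$ for $b\in\Sigma$, and $\det\cN_0$. Choose generators $c_\lambda,c'_\lambda$ of $\cM_\lambda$ and generators $e_\lambda,e'_\lambda$ of $\cM_\lambda^{-1}$. For $\cM_\lambda=\cO_U(b)$, let $c_\lambda$ be the canonical section. Multiplying $e_\lambda,e'_\lambda$ by a power of $p$, we may assume that their products with $c_\lambda,c'_\lambda$ lie in $D$.

The total space of $\cO(-1)^{\oplus2}$ over $\PP^1$ is a toric variety with homogeneous coordinates $c,c',e,e'$ of degrees $1,1,-1,-1$. Let $T_0$ be a product of copies of it, one for each $\lambda$. Our sections define a map $U\to T_0$, and hence a closed embedding of $U$ in $T_0\times\Spec A''[1/p]$. For $\cM_\lambda=\cO_U(b)$, let $\Delta_b:=\{c_\lambda=0\}$.

The map from the homogeneous coordinate ring
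\[
A''[1/p][c_\lambda,c'_\lambda,e_\lambda,e'_\lambda]\longrightarrow\bigoplus_{(n_\lambda)}H^0\Bigl(U,\bigotimes_\lambda\cM_\lambda^{n_\lambda}\Bigr)
\]
is surjective. So all sections of toric line bundles extend. If $I$ is the kernel and $\cN$ is the conormal bundle of $U$ in $T_0\times\Spec A''[1/p]$, then the graded pieces of $I/I^2$ are the modules of sections of the twists of $\cN$.

The line bundle $\det\cN=\det\cN_0\otimes\omega_{T_0}|_U$ is the restriction of a toric line bundle. Since $U$ is Dedekind and affine, $\cN$ is the direct sum of $\det\cN$ and a free module. Hence $I/I^2$ has a homogeneous basis. Lift it to homogeneous elements of $I$ and clear powers of $p$ from the denominators. These elements form a regular sequence generating the ideal of $U$ in a neighborhood of $U$, so $U$ is open and closed in their zero scheme.

Now make the flat base change $A''\to A'$. The variety $T_0$ is projective over the spectrum of the ring generated by the products of $c_\lambda,c'_\lambda$ with $e_\lambda,e'_\lambda$. These products lie in $D$, so the closure of $S$ in $T_0\times\Spec D\llbracket y\rrbracket$ is proper over $D\llbracket y\rrbracket$. Thus the closure of $S$ in $T_0\times\Spec A'$ is proper over $A$.
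\end{proof}

\subsection{Adding the sections to the boundary}
\begin{lem} \label{lem sections}
There is a model whose boundary is the reduced preimage of $\bigcup_{b\in\Sigma}S_b\cup\bigcup_{i=1}^m\Gamma_i$.
\end{lem}
\begin{proof}
For $b\in\Sigma$, let $\pi_b$ be a uniformizer at $b$ and put
\[
a_{l,b}:=\max_{i<l}\ord_b(h_l-h_i),\qquad a_{1,b}:=0.
\]
We write $\Gamma_i$ also for strict transforms. For $j=0,\dots,m$, we construct a model, with a toric morphism $T\to T_0$, which has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The boundary is the reduced preimage of $\bigcup_bS_b\cup\bigcup_{i\le j}\Gamma_i$.
\item For $i\le j$, there is a character $u_i$, regular on $T$, which restricts to $y-h_i$ up to a power of $p$. The divisors of the $u_i$ and the pullbacks of the $\Delta_b$ are supported on marked divisors.
\item If $v$ is the valuation of a boundary component lying over $b\in\Sigma$, and $l>j$, then $v(y-h_l)\le a_{l,b}\,v(\pi_b)$.
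\end{enumerate}
The case $j=0$ is Lemma \ref{lem initial model}.

\begin{cl}
Blowing up the intersection of two marked divisors, and marking the exceptional divisor, gives a new model satisfying (a)--(c).
\end{cl}
\begin{clproof}
The two divisors meet transversally on $Z$. Hence the preimage of $Z$ is its blow-up at finitely many nodes of the boundary, and the pullbacks of the $f_i$ form a regular sequence along it. Only (c) needs proof. Let $v$ be the valuation obtained by blowing up a node over $b$.

Suppose that the node lies on two components of the fiber, with valuations $v',v''$. A section of $Z\to U$ meets the fiber with total multiplicity one, so $\Gamma_l$ does not pass through the node. Thus $v=v'+v''$ on both $y-h_l$ and $\pi_b$, and (c) follows. Otherwise the node lies on some $\Gamma_i$ with $i\le j$. Then $v(\pi_b)=1$. Restricting to $\Gamma_i$ gives $v(y-h_l)\le\ord_b(h_i-h_l)\le a_{l,b}$.
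\end{clproof}

Suppose that the model for $j<m$ is given, and put $l:=j+1$. For each $b$ with $a:=a_{l,b}>0$, choose $i<l$ with $\ord_b(h_l-h_i)=a$, and consider the monomial ideal
\[
J_b:=(u_i)+\cO_T(-a\Delta_b).
\]
Let $J$ be the product of these ideals. On $S$, the corresponding ideals are
\[
(y-h_i)+\cO_S(-aS_b)=(y-h_l)+\cO_S(-aS_b).
\]
They are pairwise comaximal and contain $y-h_l$, so their product contains $y-h_l$. Since $S$ is affine, $y-h_l$ is therefore a sum of terms, each a product of some of the $y-h_i$ and of a section of a line bundle $\cO_S(-\sum a_{l,b}S_b)$. Here, in each term, every $b$ contributes one of the two kinds of factor. These sections extend by Lemma \ref{lem initial model}. Using (b), we find $\tilde g\in H^0(X[1/p],J)$ which restricts to $y-h_l$ on $Z$.

Monomial ideals can be made principal by blowing up intersections of two of the divisors involved \cite{Goward05}. By the claim, we may assume that $J=\cO_T(-F)$, where $F$ is supported on marked divisors. Regard $\tilde g$ as a section of this line bundle. By (c), it does not vanish identically on any component of a fiber. Its divisor on $Z$ is therefore $\Gamma_l$. For $i<l$, the function $h_i-h_l$ generates $J|_{\Gamma_i}$ by the definition of $a_{l,b}$. Hence $\Gamma_l$ is disjoint from $\Gamma_i$. Being a section, $\Gamma_l$ meets each fiber transversally at a point on only one component. So adding $\Gamma_l$ to the boundary preserves simple normal crossings.

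Multiply $\tilde g$ by a power of $p$ so that it is defined on $X$. Replace $T$ by the total space of $\cO_T(-F)$, and $Z$ by the graph of $\tilde g$. This adds one equation and does not change $Z$ or its closure. Mark the zero section and the preimages of the marked divisors. Let $u_l$ be the character given by the inclusion $\cO_T(-F)\subseteq\cO_T$. This is the model for $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm presentation}]
Take the model of Lemma \ref{lem sections}. The pullback of $\Spec R$ to $Z$ is finite \'etale outside the boundary. Let $\mathcal Z$ be the stack over $Z$ obtained by taking $e$-th roots of the restrictions of the marked divisors. If $e$ is divisible by all ramification indices, Abhyankar's lemma shows that the cover extends to a finite \'etale cover $\mathcal Z'\to\mathcal Z$. Since $\mathcal Z'$ is normal and $R$ is integral over $A$, the map to $\Spec R$ extends to $\mathcal Z'$.

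Now pull back $Z$ and its equations along $[e]\times\mathrm{id}\colon X\to X$. This map is finite and flat, so the conditions of Definition \ref{defn presentation} (2) are preserved. It multiplies every invariant divisor by $e$, so the preimage $Z_e$ of $Z$ maps to $\mathcal Z$. We take $Y:=Z_e\times_{\mathcal Z}\mathcal Z'$.
\end{proof}

\section{A tubular neighborhood and its tilt}
In this section, $d\ge2$ is arbitrary. We extend $Y$ to an \'etale neighborhood on which the toric perfectoid tower can be used, and compare this neighborhood with a Noetherian object of characteristic $p$.

\begin{setting} \label{setting tube}
Fix a toric presentation of $R$. Choose a coherent $\cO_X$-subalgebra of the direct image of $\cO_Y$ which contains the image of $R$ and becomes everything after inverting $p$. It exists because $R$ is finite over $A$ and every local section of $\cO_Y$ becomes integral over $\cO_X$ after multiplication by a power of $p$. Let $\cY$ be its spectrum, and let $Y_0$ be the image of $\cY/p$ in $X/p$. Then $Y_0$ is proper and surjective over $k\llbracket\ux\rrbracket$. It has dimension at most $d-1$, and codimension at least $s$ in $X/p$.

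Put
\begin{align*}
X_n&:=T\times\Spec W(k)[p^{1/p^n}]\llbracket\ux^{1/p^n},\underline t^{1/p^n}\rrbracket,\\
X_n^\flat&:=T\times\Spec k\llbracket\tau^{1/p^n},\ux^{1/p^n},\underline t^{1/p^n}\rrbracket,
\end{align*}
with transition maps given by $[p]$ on $T$. Then $X_n/p=X_n^\flat/\tau$, and $X_n^\flat$ is the $p^n$-th root of $X^\flat:=X_0^\flat$. A toric line bundle $L$ has a natural $p^n$-th root $L^{1/p^n}$ on $X_n$ and on $X_n^\flat$.

A \emph{system} of rings or modules is a presheaf on the finite set of invariant affine open subsets of $T$. We call these subsets \emph{charts} and omit them from the notation. A \emph{section} of a system is a compatible family of elements, and $R\Gamma$ denotes the \v Cech complex for the maximal charts. Let $O_n$ and $O_n^\flat$ be the systems of $p$-adically and $\tau$-adically completed coordinate rings of $X_n$ and $X_n^\flat$. Put $O:=O_0$ and $O^\flat:=O_0^\flat$. The completion $P$ of $\bigcup O_n$ is perfectoid, and its tilt is the completed perfection of $O^\flat$. Let $\bar C$ be the system of $p$-adically completed coordinate rings of $\cY$. It is a system of $p$-torsionfree $R$-algebras, finite over $O$.
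\end{setting}

\subsection{The neighborhood}
\begin{lem} \label{lem tube}
There are an integer $N\ge1$, a system of pairs $(B,B^+)$ which are finite \'etale over the rational localizations $\{|f_i|\le|p|^N\text{ for all }i\}$ of $(O[1/p],O)$, and a system of $O$-algebras $C$ with a map $C\to B^+$, satisfying the following conditions.
\begin{enumerate}
\item Each $z_i:=f_i/p^N$ is a section of $C\otimes L_i$. We have $C/(\underline z)=\bar C$ and $B/(\underline z)=\bar C[1/p]$.
\item The map $K(\underline z;C)\to\bar C$ is a quasi-isomorphism.
\item On each chart, the image of $C$ lies in the closure of a finitely generated $O$-subalgebra of $B^+$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $O^{(N)}$ be the $p$-adic completion of $O[\underline f/p^N]$. In $\varinjlim_NO^{(N)}[1/p]$, the ideal generated by $\underline f$ is contained in $p\varinjlim_NO^{(N)}$. The ring $\varinjlim_NO^{(N)}$ is henselian along $p$, so this ideal is henselian. The quotient by it is $O[1/p]/(\underline f)$. Finite \'etale algebras lift uniquely along henselian ideals, and there are only finitely many charts. Hence, for some $N_0$, the algebras $\bar C[1/p]$ lift to a system $B'$ of finite \'etale $O^{(N_0)}[1/p]$-algebras. The sequence $\underline f$ is Koszul-regular on $B'$, by flatness and Definition \ref{defn presentation} (2).

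Choose a subsystem $C'\subseteq B'$ of finitely generated $O^{(N_0)}$-algebras such that $C'[1/p]=B'$ and the image of $C'$ in $\bar C[1/p]$ is $\bar C$. To do this, lift generators of $\bar C$, add generators of $B'$ multiplied by large powers of $p$, and add the generators already chosen on larger charts. Let $I$ be the kernel of $C'\to\bar C$. For large $N$ we have $p^NI\subseteq(\underline f)C'$. Put
\[
C:=C'[\underline f/p^N]\subseteq B',\qquad B:=B'\otimes_{O^{(N_0)}}O^{(N)},
\]
and let $B^+$ be the integral closure of $O^{(N)}$ in $B$.

Since $I\subseteq(\underline z)C$, we have $C/(\underline z)=\bar C$. On a chart, the surjection from a polynomial ring in $s$ variables over $\bar C$ to $\operatorname{gr}_{(\underline z)}C$ is injective after inverting $p$, and hence is injective. So $\underline z$ is quasi-regular. As $C$ is Noetherian, (2) follows.

Each chosen generator $c$ of $C'$ satisfies $\Phi(c)\in(\underline f)B'$ for a monic polynomial $\Phi$ over $O$. After increasing $N$, the image of $\Phi(c)$ lies in $B^+$, and therefore so does that of $c$. This gives the map $C\to B^+$, and (3) is clear.
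\end{proof}

Put $B_n:=B\otimes_OO_n$, and let $(B_\infty,B_\infty^+)$ be the pullback of $(B,B^+)$ to $P$. The union of the $B_n$ is dense in $B_\infty$. By (T1) and (T2), the tilt of this pair is the completed perfection of a system of standard \'etale pairs $(Q[1/\tau],Q)$ over $(O^\flat[1/\tau],O^\flat)$. Writing $Q_\infty:=\bigcup_qQ^{1/q}$, we have
\begin{equation} \label{eq tilt}
B_\infty^+/p=Q_\infty/\tau.
\end{equation}

On each chart, $Q$ is the normalization, in a finite \'etale cover of the generic fiber, of the completion of a finitely generated birational $O^\flat$-algebra. These rings are $F$-finite and hence excellent. So $Q$ is Noetherian and $F$-finite, $Q/\tau$ is finitely generated over $O^\flat$, and $Q[1/\tau]$ is regular. Normalization commutes with completed localization, so the rings $Q$ glue to a formal scheme which is affine over the completion of $X^\flat$.

\subsection{Lattices at finite level}
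For $q=p^e$ and $e\le n\le\infty$, put
\[
Q_{q,n}:=Q^{1/q}\otimes_{O_e^\flat}O_n^\flat,\qquad\text{where }O_\infty^\flat:=\bigcup_nO_n^\flat.
\]
This ring is $\tau$-torsionfree by flatness. By \'etaleness it becomes $Q^{1/p^n}[1/\tau]$ after inverting $\tau$, so it is a subring of $Q_\infty$. Let $\Lambda_{q,\infty}\subseteq B_\infty^+$ be the subring of elements whose class under \eqref{eq tilt} comes from $Q_{q,\infty}$, and put $\Lambda_{q,n}:=\Lambda_{q,\infty}\cap B_n$. The rings $\Lambda_{q,\infty}$ are open and closed in $B_\infty^+$, and they increase with $q$ to $B_\infty^+$.

\begin{lem} \label{lem lattice}
If $q$ is sufficiently large, and $n$ is sufficiently large in terms of $q$, then $\Lambda_{q,n}$ is $p$-adically complete, and \eqref{eq tilt} induces an isomorphism of systems of $O_n$-algebras
\[
\Lambda_{q,n}/p^{1/p}\cong Q_{q,n}/\tau^{1/p}.
\]
\end{lem}
\begin{proof}
Since $Q^{1/p}$ is finite over $Q$, there is $c$ with $\tau^cQ^{1/p}\subseteq Q_{1,1}$. Taking roots and iterating gives
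\[
\tau^{2c/q}Q_\infty\subseteq Q_{q,\infty}.
\]
Take $q\ge2cp$. Then $\tau Q_\infty\subseteq\tau^{1/p}Q_{q,\infty}$ and $pB_\infty^+\subseteq p^{1/p}\Lambda_{q,\infty}$. Hence \eqref{eq tilt} induces
\begin{equation} \label{eq infinite level}
\Lambda_{q,\infty}/p^{1/p}\cong Q_{q,\infty}/\tau^{1/p}.
\end{equation}
The two rings in the statement embed in the two sides of \eqref{eq infinite level}: the first by definition, and the second by faithful flatness. It remains to compare their images on each chart.

Choose finitely many generators of $Q^{1/q}/\tau$ over $O_e^\flat$. By density, for large $n$ they lift to elements $\lambda_j\in\Lambda_{q,n}$. By \eqref{eq infinite level}, the ring $P[\lambda_j]$ is dense in $\Lambda_{q,\infty}$. The monomial basis gives an $O_n$-linear retraction $P\to O_n$, and hence a continuous $B_n$-linear retraction $\pr\colon B_\infty\to B_n$. It maps $P[\lambda_j]$ onto $O_n[\lambda_j]$, so it maps $\Lambda_{q,\infty}$ onto $\Lambda_{q,n}$. Thus $\Lambda_{q,n}$ is a direct summand of $\Lambda_{q,\infty}$, and in particular is complete.

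Write an element of $\Lambda_{q,n}$ as an element of $P[\lambda_j]$ modulo $p^{1/p}\Lambda_{q,\infty}$ and apply $\pr$. This shows that the $\lambda_j$ generate $\Lambda_{q,n}/p^{1/p}$ over $O_n$. So the two images agree.
\end{proof}

\subsection{Roots of the equations}
\begin{lem} \label{lem roots}
The following statements hold.
\begin{enumerate}
\item There are $q_1$ and sections $w_i$ of $Q^{1/q_1}\otimes L_i$ which correspond to $z_i$ under \eqref{eq tilt}.
\item For every $q_0>1$ there is $n$ such that each $z_i$ is a finite sum
\[
z_i=v_i^{q_0}+p\sum_j\prod_{l=1}^{q_0}v_{ijl},
\]
where $v_i$ and $v_{ijl}$ are sections of $(B_n\cap B_\infty^+)\otimes L_i^{1/q_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
We fix $i$ and omit it. Let $\cP$ be the $p$-adic completion of
\[
\bigoplus_{\alpha\in\Z[1/p]_{\ge0}}\ \bigcup_nH^0(X_n,L^\alpha).
\]
This is a completed monoid algebra of a uniquely $p$-divisible monoid over a perfectoid ring. It is therefore perfectoid, and $\cP^\flat$ is described in the same way using the $X_n^\flat$. Let $\cP_\alpha$ and $\cP^\flat_\alpha$ be the completed homogeneous parts. On each chart, a trivialization of $L$ by a character gives a map $\cP\to P$.

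\begin{cl}
For every $\mu\ge0$, we can write $f=\sum_{j\ge0}p^jg_j^\sharp$ with $g_j\in\cP_1^\flat$, such that
\[
|g_j|\le\max(|g_0|,|\tau|^\mu)\quad\text{for all }j
\]
at every point of $\Spa(\cP^\flat[1/\tau],\cP^\flat)$.
\end{cl}
\begin{clproof}
For $\mu=0$, use $\cP_1/p=\cP_1^\flat/\tau$. Given an expansion for $\mu$, define $g_j'$ by the identity
\[
\sum_{j\ge0}p^j[g_j']=[g_0]+\sum_{j\ge1}p^{j-1}[\tau g_j]\quad\text{in }W(\cP^\flat).
\]
Applying Fontaine's map gives $f=\sum p^jg_j'^\sharp$. The Teichm\"uller coefficients of a sum are integral polynomials, homogeneous of degree one, in $p$-power roots of the coefficients of the summands. Hence $g_j'\in\cP_1^\flat$ and $|g_j'|\le\max(|g_0|,|\tau|^{\mu+1})$. If $|g_0|>|\tau|^{\mu+1}$, then $|\tau g_1|<|g_0|$, so $g_0'=g_0+\tau g_1$ satisfies $|g_0'|=|g_0|$. This proves the inequality for $\mu+1$.
\end{clproof}

Take $\mu=N$. At a point where $|g_0|>|\tau|^N$, we have $|f|=|g_0^\sharp|>|p|^N$. Hence $|g_j|\le|\tau|^N$ on $\Spa(B_\infty,B_\infty^+)$ for all $j$. It follows that the $g_j^\sharp/p^N$ are sections of $B_\infty^+\otimes L$, and that $z\equiv g_0^\sharp/p^N\pmod p$.

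Approximate $g_0$ modulo $\tau^{N+1}$ by a section $g$ of $L$ on some $X_n^\flat$, and put $q_1:=p^n$. Then $w:=g/\tau^N$ is a section of $Q^{1/q_1}\otimes L$, since $Q^{1/q_1}$ is normal. This proves (1).

For (2), choose $n$ and $a_0,\dots,a_N\in H^0(X_n,L^{1/q_0})$ with $a_j\equiv(g_j^{1/q_0})^\sharp\pmod{p^{N+1}}$. We may assume that $p^n\ge q_0$. Then
\[
f=\sum_{j=0}^Np^ja_j^{q_0}+p^{N+1}h\quad\text{with }h\in H^0(X_n,L).
\]
The $a_j/p^{N/q_0}$ are sections of $(B_n\cap B_\infty^+)\otimes L^{1/q_0}$. The section $h$ is a finite sum of characters with coefficients in the base ring of $X_n$. After increasing $n$, each of these characters is the $q_0$-th power of a section of $L^{1/q_0}$. Dividing by $p^N$ gives (2).
\end{proof}

Put $\bar w_i:=w_i^{q_1}$, which is a section of $Q\otimes L_i^{q_1}$. The rings $Q/(\tau,\underline{\bar w})$ glue to a scheme $Z^\flat$. Let $\cF$ be the quotient of $Q/(\underline{\bar w})$ by its $\tau$-power torsion.

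\begin{lem} \label{lem zero locus}
The following statements hold.
\begin{enumerate}
\item $Z^\flat$ is proper and surjective over $k\llbracket\ux\rrbracket$, and $\dim Z^\flat\le d-1$.
\item The homology of the cone of $K(\underline{\bar w};Q)\to\cF$ has a finite filtration by coherent sheaves on $Z^\flat$.
\item The support of $\cF/\tau$ is $Z^\flat$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $B_\infty^+/(p,\underline z)=Q_\infty/(\tau,\underline w)$ is integral over $O/p$, and $Q/(\tau,\underline{\bar w})$ maps to it with nil kernel, inducing a homeomorphism on spectra. Since $Z^\flat$ is of finite type over $X/p$, it is finite over $X/p$. Its image lies in $Y_0$, because $B_\infty^+/(p,\underline z)$ is an algebra over $C/(p,\underline z)=\bar C/p$. Conversely, every point of $\cY/p$ is the center of a valuation on $\bar C[1/p]=B/(\underline z)$, and this valuation lifts to $\Spa(B_\infty,B_\infty^+)$. So the image of $Z^\flat$ is $Y_0$, which proves (1).

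Let $\mathfrak P$ be a prime of $Q$ containing $(\tau,\underline{\bar w})$, and let $\mathfrak p$ be its contraction to $O^\flat$. Since $\mathfrak p$ lies in $Y_0$, its height is at least $s+1$. The residue field extension is finite. By the description of $Q$ after \eqref{eq tilt} and the dimension formula, $\operatorname{ht}\mathfrak P=\operatorname{ht}\mathfrak p\ge s+1$.

A minimal prime of $(\underline{\bar w})$ has height at most $s$, so it does not contain $\tau$. This proves (3). The ring $Q$ is normal and catenary, and $\tau$ lies in its Jacobson radical. Hence each such minimal prime has height exactly $s$. As $Q[1/\tau]$ is regular, $\underline{\bar w}$ is Koszul-regular on $Q[1/\tau]$. The homology of the cone in (2) is therefore a finite $Q/(\underline{\bar w})$-module killed by a power of $\tau$, which proves (2).
\end{proof}

\section{Construction of the sequence}
We now cut the lattices of Lemma \ref{lem lattice} by matrix roots of the equations, and estimate the resulting complexes in characteristic $p$.

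\begin{thm} \label{thm criterion}
If $R$ has a toric presentation over $A$, then $R$ has a lim Cohen--Macaulay sequence.
\end{thm}
\begin{proof}
We keep the notation of Section 4, so $N$, $Q$, $q_1$ and $\underline{\bar w}$ are fixed. Below, $c$ denotes constants which depend only on these data.

\medskip\noindent\textbf{Step 1: The complex.}
Fix a large $q_0$, and choose $v_i,v_{ijl}$ as in Lemma \ref{lem roots} (2). Since $v_i^{q_0}\equiv z_i\pmod p$ and $Q_\infty$ is perfect, on each chart the class of $v_i$ in $Q_\infty/\tau$ has the form
\[
w_i^{1/q_0}+\tau^{1/q_0}v_i'\quad\text{with }v_i'\in Q_\infty.
\]
Choose $q\ge q_0q_1$ and then $n$, both as large as we wish, so that Lemma \ref{lem lattice} applies to $\Lambda:=\Lambda_{q,n}$. By Lemma \ref{lem tube} (3), we may assume that $\Lambda$ contains the image of $C$. We may also assume that it contains the $v_i$ and $v_{ijl}$, and that $v_i'\in Q^{1/q}$. Then
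\begin{equation} \label{eq reduction}
\Lambda/p^{1/q_0}\cong Q_{q,n}/\tau^{1/q_0},\qquad v_i\longmapsto w_i^{1/q_0}.
\end{equation}

Apply Lemma \ref{lem MF} to
\[
z_i=v_i^{q_0}+\sum_j\prod_{l=1}^{q_0}(p^{1/q_0}v_{ijl}).
\]
We obtain a square matrix $\psi_i$, of some size $\nu_i$, whose entries are sections of $\Lambda\otimes L_i^{1/q_0}$. It satisfies
\[
\psi_i^{q_0}=z_i,\qquad\psi_i\equiv v_iU_i\pmod{p^{1/q_0}}
\]
with $U_i\in GL_{\nu_i}(\Z)$. Define
\[
E_i:=\bigl[(\Lambda\otimes L_i^{-1/q_0})^{\nu_i}\xrightarrow{\ \psi_i\ }\Lambda^{\nu_i}\bigr],\qquad
E:=E_1\otimes_\Lambda\dots\otimes_\Lambda E_s.
\]
The matrix $\psi_i^{q_0-1}$ is a null-homotopy for multiplication by $z_i$ on $E_i$, and its square is zero for degree reasons. Hence $E$ is a differential graded module over the Koszul algebra $K(\underline z;C)$. By Lemma \ref{lem tube} (2), this algebra maps quasi-isomorphically to the system of $R$-algebras $\bar C$. So
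\[
G:=R\Gamma\bigl(E\otimes^L_{K(\underline z;C)}\bar C\bigr)
\]
is an object of $D(R)$. As a complex of $A$-modules, it is quasi-isomorphic to the \v Cech complex $R\Gamma(E)$. That complex is linear over $W(k)[p^{1/q_0}]$, its terms are $p$-adically complete and $p$-torsionfree, and its length is independent of $q_0,q,n$.

\medskip\noindent\textbf{Step 2: Reduction to characteristic $p$.}
By \eqref{eq reduction}, $E/p^{1/q_0}$ is quasi-isomorphic to a direct sum of copies of
\[
K(\tau^{1/q_0},\underline w^{1/q_0};Q_{q,n}).
\]
For every $m$, the sheaf $[m]_*\cO_T$ is a direct sum of toric line bundles taken from a finite set independent of $m$ \cite{Thomsen00}. Indeed, the summands are the $\cO_T(\lfloor\operatorname{div}(u)/m\rfloor)$, where the character $u$ runs through residue classes modulo $m$, and $u/m$ can be chosen in a bounded set. Let $\cL_1,\dots,\cL_t$ consist of this finite set together with the $L_i$.

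Put $a:=q/q_0$, and identify $Q^{1/q}$ with $Q$ by the $q$-th power map. This preserves lengths, since $k$ is perfect. The module $Q_{q,n}$ becomes a direct sum of modules $Q\otimes\cL_j$, and the elements $\tau^{1/q_0}$, $w_i^{1/q_0}$, $x_j$ become $\tau^a$, $\bar w_i^{a/q_1}$, $x_j^q$.

The Koszul complex of $\bar w_i^{a/q_1}$ is an iterated extension of the twists of the Koszul complex of $\bar w_i$ by $L_i^{-q_1j}$ for $0\le j<a/q_1$. Similarly, $K(p;G)$ is an iterated extension of $q_0$ copies of $K(p^{1/q_0};G)$. Therefore $K(p;G)$ is an iterated extension of finitely many complexes
\[
\Xi(\bn):=R\Gamma\bigl(K(\tau^a,\underline{\bar w};Q)\otimes\cL^{\bn}\bigr),\qquad|\bn|\le sa+1,
\]
on which $\ux$ acts as $\ux^q$. For large $q_0$ we have $|\bn|\le q$.

By Lemma \ref{lem zero locus}, each $\Xi(\bn)$ has finitely generated homology over $k\llbracket\ux\rrbracket$. Since $G$ is derived $p$-complete, it has finitely generated homology over $A$. Moreover, $\beta_i(G)=0$ outside a range which is independent of $q_0,q,n$.

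\medskip\noindent\textbf{Step 3: The estimate.}
Let $\rho$ be the rank of $H^0(Z^\flat,\cF/\tau)$ over $k\llbracket\ux\rrbracket$. By Lemmas \ref{lem zero locus} and \ref{lem Koszul}, $\rho>0$.

\begin{cl}
The complex $K(\ux^q;\Xi(\bn))$ has Euler characteristic $\rho aq^{d-1}$. The total length of its homology in nonzero degrees is at most $c(q^{d-1}+a^2q^{d-2})$.
\end{cl}
\begin{clproof}
By Lemma \ref{lem zero locus} (2), the complex $K(\underline{\bar w};Q)$ is built from $\cF$ and shifts of finitely many coherent sheaves $\cG$ on $Z^\flat$, all independent of $q_0,q,n$. We have $K(\tau^a;\cG)=\cG\oplus\cG[1]$. So these sheaves contribute zero to the Euler characteristic. By Lemma \ref{lem Koszul}, they contribute at most $cq^{d-1}$ to the total length.

The complex $K(\tau^a;\cF)\simeq\cF/\tau^a$ is filtered by $a$ copies of $\cF/\tau$. By Lemma \ref{lem Koszul}, each copy contributes $\rho q^{d-1}$ to the Euler characteristic, and at most $caq^{d-2}$ to the length in nonzero degrees.
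\end{clproof}

Euler characteristics are additive, and lengths are subadditive, in exact triangles. The claim therefore gives $\chi(G)>0$ and
\[
\frac{\beta'(G)}{\chi(G)}\le\frac c\rho\Bigl(\frac1a+\frac aq\Bigr)=\frac c\rho\Bigl(\frac{q_0}q+\frac1{q_0}\Bigr).
\]
The right side is arbitrarily small if we first take $q_0$ large and then take $q$ large. Lemma \ref{lem complexes} completes the proof.
\end{proof}

\begin{thm} \label{thm main}
Let $R$ be a three-dimensional complete Noetherian local domain of mixed characteristic with perfect residue field $k$. Then $R$ has a lim Cohen--Macaulay sequence.
\end{thm}
\begin{proof}
By Cohen's structure theorem, $R$ is finite over a subring $W(k)\llbracket x,y\rrbracket$. Apply Theorems \ref{thm presentation} and \ref{thm criterion}.
\end{proof}

\begin{cor} \label{cor dim at most three}
Every complete Noetherian local ring of dimension at most three whose residue field is perfect of positive characteristic has a lim Cohen--Macaulay sequence.
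\end{cor}
\begin{proof}
We may replace the ring by its quotient by a minimal prime of maximal dimension. In dimension at most two, the normalization is a maximal Cohen--Macaulay module. In characteristic $p$, the ring is $F$-finite and its Frobenius pushforwards form a lim Cohen--Macaulay sequence \cite[Theorem 5.4]{BHM}. The remaining case is Theorem \ref{thm main}.
\end{proof}

\begin{rem} \label{rem higher dim}
The hypothesis $d=3$ is used only in Section 3. There it ensures that the base $U$ is an affine Dedekind scheme, so that the conormal bundle splits and the ideals $J_b$ are comaximal on $S$. The numbers $\beta_i$ can only decrease under localization. In dimension four, the generic fiber has three-dimensional local rings of characteristic zero, and the obstructions of \cite{AC26} become relevant. Some hypothesis such as that of Theorem \ref{thm criterion} should therefore be expected in higher dimension.
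\end{rem}

\appendix
\section{Proof of Lemma \ref{lem Koszul}} \label{appendix}
We use the following standard bound \cite{Seibert89}. If $M$ is a finitely generated $k\llbracket\ux\rrbracket$-module of dimension at most $j$, then the total length of $H_*(\ux^q;M)$ is $O(q^j)$.

\begin{cl}
Suppose that the support of $\cG$ has dimension at most $j$. Then there is $c$ such that, for all $i$ and $|\bn|\le q$,
\[
h_i(q,\bn)\le cq^j,\qquad|h_i(q,\bn)-h_i(q,0)|\le c|\bn|q^{j-1}.
\]
\end{cl}
\begin{clproof}
The cohomology modules of $\cG$ have dimension at most $j$, so the first inequality holds for $\bn=0$. It then follows in general from the second. We prove the second by induction on $j$. For $j=0$, twisting does not change $\cG$.

Let $j>0$ and let $\cL$ be one of the given line bundles. The sheaves $\cG$ and $\cG\otimes\cL$ are isomorphic near the generic points of their support. Extend the graph of an isomorphism to a coherent subsheaf of $\cG\oplus(\cG\otimes\cL)$. The two projections from this subsheaf have kernels and cokernels whose supports have dimension less than $j$. Apply the induction hypothesis to these finitely many sheaves. It follows that changing one coordinate of $\bn$ by one changes $h_i$ by at most $cq^{j-1}$. We reach $\bn$ from $0$ in $|\bn|$ such steps.
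\end{clproof}

The claim with $j=d-1$ gives the first assertion of the lemma.

Since $Z$ is proper and $\dim Z\le d-1$, its fiber over the generic point of $\Spec k\llbracket\ux\rrbracket$ is finite. Hence $H^i(Z,\cG\otimes\cL^{\bn})$ is torsion for $i>0$, and $H^0(Z,\cG\otimes\cL^{\bn})$ has rank $\rho$ for every $\bn$. This gives the formula for the Euler characteristic, and the positivity of $\rho$ when the support of $\cG$ is dominant.

Finally, there is a map $k\llbracket\ux\rrbracket^{\oplus\rho}\to R\Gamma(Z,\cG)$ whose cone has torsion homology. So $h_i(q,0)=O(q^{d-2})$ for $i\ne0$. The second inequality of the claim now gives the remaining assertion. \qed

\end{document}
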